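\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\title{Detecting hyperbolicity in ${\rm Out}(F_n)$ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An automorphism of a free group $F_n$ is hyperbolic if its mapping torus is Gromov hyperbolic. We show that for fixed $n$, hyperbolicity can be decided in time polynomial in the total length of the images of the generators. No irreducibility is assumed. Along the way we solve the twisted conjugacy problem for hyperbolic automorphisms in polynomial time, with the automorphism as part of the input.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{mapping torus} of an automorphism $\Phi$ of the free group $F_n=\langle a_1,\dots,a_n\rangle$ is the group
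\[E_\Phi=\langle F_n,t\mid tgt^{-1}=\Phi(g)\rangle.\]
It only depends on the class of $\Phi$ in ${\rm Out}(F_n)$. By \cite{BF92,Br00}, it is Gromov hyperbolic if and only if $\Phi$ is \emph{atoroidal}, which means that no positive power of $\Phi$ fixes a nontrivial conjugacy class. In this case every nontrivial conjugacy class grows exponentially.

The existence of \emph{some} exponentially growing class can be detected with hyperbolic graphs attached to $F_n$ and its free factors. Bestvina and Feighn \cite{BF14} do this with a finite product of hyperbolic spaces. Hamenst\"adt and Hensel \cite{HH24} show that a single graph suffices for $n=3$, and they conjecture the same for all $n$. We do not address this conjecture. We use splittings of free factors to treat the question whether \emph{all} classes grow exponentially, and how fast one can tell.

Hyperbolicity is known to be decidable, for example by the work of Feighn and Handel \cite{FH18}. To our knowledge, no polynomial bound on the running time was known. Put $\Vert\Phi\Vert=\sum_i\vert\Phi(a_i)\vert$. We prove

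\begin{theorem}\label{main}
For every $n\geq 2$ there is an algorithm which decides in time polynomial in $\Vert\Phi\Vert$ whether the mapping torus of $\Phi\in{\rm Aut}(F_n)$ is hyperbolic. If it is not, the algorithm returns a straight-line program for a nontrivial element whose conjugacy class is periodic.
\end{theorem}

The closest earlier result is due to Kapovich.

\begin{theorem}[\cite{Ka19}]
For fixed $n$, it can be decided in time polynomial in $\Vert\Phi\Vert$ whether the outer class of $\Phi$ is fully irreducible.
\end{theorem}

The methods of \cite{Ka19} also find the periodic classes of an expanding irreducible train track map. For reducible automorphisms a further problem appears. Let $\Psi$ be an atoroidal automorphism of a free group $A$, let $u,v\in A$, and extend $\Psi$ to $A*\langle x\rangle$ by $x\mapsto v^{-1}xu$. If
\[wv=u\Psi(w)\]
for some $w\in A$, then the class of $xw$ is fixed. No transition matrix shows this. One has to solve the displayed \emph{twisted conjugacy problem} uniformly in $\Psi$, and for words $u,v$ for which the train track algorithm only provides an exponential length bound. We obtain the following.

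\begin{theorem}\label{twisted}
Fix $n$, and let $\Phi\in{\rm Aut}(F_n)$ be atoroidal.
\begin{enumerate}
\item If $g\neq1$ and both $g$ and $\Phi^q(g)$ have cyclically reduced length at most $2^L$, then $\vert q\vert$ is bounded by a polynomial in $\Vert\Phi\Vert+L$.
\item Given $\Phi$ and straight-line programs of size at most $L$ for $u,v\in F_n$, one can decide in time polynomial in $\Vert\Phi\Vert+L$ whether $wv=u\Phi(w)$ has a solution, and find a program for it if so.
\end{enumerate}
The polynomials depend only on $n$.
\end{theorem}

Twisted conjugacy is decidable by \cite{BMMV06,BM16}, and the orbit problem by \cite{Br10}. In a \emph{fixed} hyperbolic group the compressed conjugacy problem has a polynomial time solution \cite{HLS19}, but there the constants depend on the group. Our results have two limitations. The degrees of the polynomials depend on $n$. Moreover, we obtain no polynomial bound in terms of word length in ${\rm Out}(F_n)$, which can be as small as $\log\Vert\Phi\Vert$.

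We represent $\Phi$ by a train track map on a free splitting, and do the same recursively for the vertex groups. Paths in vertex groups are stored in compressed form, as in Schleimer's solution of the word problem for ${\rm Aut}(F_n)$ \cite{Sc08}. It is known that the iterates of a path eventually split into legal paths and Nielsen paths \cite[Lemma 4.2.6]{BFH00}. Our main estimate says that this takes time polynomial in $\Vert\Phi\Vert$ and in the \emph{logarithm} of the length of the path. It allows us to compute a fixed point or an invariant ray for each lift of the train track map. The use of a limit tree for this purpose goes back to \cite{GJLL98}, and the comparison of invariant rays appears in \cite{BM16,FH18}.

The article is organized as follows. Section \ref{sec:words} collects what we need on compressed words. In Section \ref{sec:towers} we construct the train track maps, and Section \ref{sec:nielsen} contains the main estimate. The two parts of Theorem \ref{twisted} are shown in Sections \ref{sec:growth} and \ref{sec:lifts}. We deduce Theorem \ref{main} in Section \ref{sec:periodic}.

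\section{Compressed words and free splittings}\label{sec:words}

The number $n$ is fixed throughout, and $N=\Vert\Phi\Vert$ is the size of the automorphism we start with. A quantity is \emph{polynomial} if it is bounded by a polynomial, depending only on $n$, in $N$ and the size of any further input.

A \emph{straight-line program}, or simply a \emph{program}, is a list of instructions. Each defines a new variable as a letter, as the inverse of an earlier variable, or as a product of two earlier variables. The size is the number of instructions, and a program of size $L$ describes a word of length at most $2^L$. We use the following facts \cite{Li07,Lo14,Sc08}.

\begin{proposition}\label{tools}
The following tasks can be carried out in polynomial time for words given by programs: compute a program for the free reduction, compute the number of occurrences of each letter, compute a program for the subword between two positions, test equality, count the occurrences of one word in another, and find the first such occurrence.
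\end{proposition}

\begin{lemma}\label{substitute}
Let $\Psi$ be an automorphism given by programs of size $K$. A program of size $L$ which may also contain instructions $x=\Psi(y)$ can be converted into an ordinary program in time polynomial in $K+L$.
\end{lemma}
\begin{proof}
Stacking copies of the programs for $\Psi$ yields programs for the images of the letters under $\Psi^j$, $j\leq L$. For the $i$-th variable $x$ introduce variables for $\Psi^j(x)$, $0\leq j\leq L-i$. Each of them is defined from earlier ones without applying $\Psi$.
\end{proof}

Let $F$ be free of rank at most $n$. A \emph{free splitting} of $F$ is a cocompact simplicial $F$-tree $T$ with trivial edge stabilizers. Choose a vertex in each orbit, a basis of its stabilizer, and one direction at this vertex from each orbit of directions. An edge path is then described by a word in the edges of $T/F$, separated by \emph{labels} in the vertex groups. Tightening a path is free reduction of its word. Two edge paths are translates of each other if and only if their words agree apart from the initial and the final label. Thus Proposition \ref{tools} applies to geodesics in $T$.

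Suppose that $\Phi\in{\rm Aut}(F)$ permutes the nontrivial vertex stabilizers. A \emph{representative} of $\Phi$ is a map $f:T\to T$ with $f(gx)=\Phi(g)f(x)$ which sends vertices to vertices and edges to edge paths. An element $s=gt^k\in E_\Phi$ has \emph{height} $k$. If $k\geq 0$, it acts on $T$ by $sx=gf^k(x)$. We put $s_\#[x,y]=[sx,sy]$, and we define $f_\#$ in the same way.

If $f$ collapses no edge, then it induces a map $Df$ on directions. A point, direction, turn or geodesic is called \emph{periodic} if its $F$-orbit is periodic under $f$.

\begin{lemma}\label{injective}
Suppose that $f$ collapses no edge.
\begin{enumerate}
\item Distinct directions in the same orbit have distinct images.
\item Two elements of the same height which agree on a direction are equal.
\item The map $f$ is injective on periodic points, and $Df$ is injective on periodic directions.
\end{enumerate}
\end{lemma}
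\begin{proof}
The first two parts hold since directions have trivial stabilizers. Distinct periodic orbits have distinct images. So for the third part it remains to consider a periodic point $x$ with $f(gx)=f(x)$. If ${\rm Stab}(x)$ is nontrivial, then ${\rm Stab}(fx)=\Phi({\rm Stab}(x))$. If it is trivial, then so is ${\rm Stab}(fx)$, by periodicity. In both cases $gx=x$.
\end{proof}

\begin{lemma}\label{roots}
If $\Phi$ is atoroidal, then height is injective on the centralizer of any element of positive height. In particular, if $s,s'$ have height one and $s^j=s'^j$ for some $j\geq1$, then $s=s'$.
\end{lemma}
\begin{proof}
An element of height zero in such a centralizer has a periodic conjugacy class.
\end{proof}

\section{Towers of train track maps}\label{sec:towers}

The \emph{transition matrix} $M$ of a representative $f$ is indexed by the edge orbits. Its entry $M_{e,e'}$ counts how often $f(e')$ crosses the orbit of $e$. Let $\lambda$ be its spectral radius. If $M$ is irreducible, a positive left eigenvector defines a metric on $T$ in which $f$ stretches each edge by $\lambda$. If in addition $\lambda=1$, then $M$ is a permutation matrix and $f$ is an isometry.

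A turn is \emph{illegal} if an iterate of $Df$ identifies its two directions. A geodesic is \emph{legal} if it has no illegal turn. We call $f$ a \emph{train track map} if it sends edges to legal geodesics.

\begin{definition}
A \emph{tower} for an automorphism of a free group of rank at least two consists of the following.
\begin{enumerate}
\item A train track representative with irreducible transition matrix, on a nontrivial minimal free splitting without vertices of valence two. It has to preserve the orbit of each vertex with nontrivial stabilizer.
\item For each such orbit, a tower for the automorphism of the vertex group induced by an element of height one which fixes the vertex.
\end{enumerate}
\end{definition}

The number of trees in a tower is bounded in terms of $n$, and each has at most $3n$ edge orbits. Recursively, the bases of the vertex groups and the edges outside a maximal tree of the quotient determine an \emph{adapted basis} of the group.

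The following construction is the algorithm of Bestvina and Handel \cite{BH92}, in its version for free products \cite{CT94,Ly22}. The idea of bounding its length by counting matrices is taken from Bell's appendix to \cite{Ka19}. We give the details since we have to control the labels.

\begin{proposition}\label{tower}
Suppose that $\Phi$ acts trivially on $H_1(F_n,\mathbb Z/3)$. In polynomial time one can find either a generator of a rank one free factor with invariant conjugacy class, or a tower whose transition matrices have polynomial entries. The output, including the base change to an adapted basis in both directions, is given by programs.
\end{proposition}
\begin{proof}
For such $\Phi$, every periodic conjugacy class of free factors is invariant \cite[Part II, Theorem 3.1]{HM20}. Since free factors are malnormal, this property passes to restrictions of $\Phi$ to free factors. We stop whenever an invariant factor of rank one appears.

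We argue by induction on the rank and allow a more general input. It consists of a representative $f$ on a free splitting without global fixed point, together with towers for the vertex groups. The number of edge orbits and the sum of the entries of $M$ are polynomial, and the labels are given by programs. Initially we take the Cayley tree.

\emph{Step 1: Simplification.} Apply the first possible one of the following moves, tighten the images of edges, and repeat.

(i) If there is a vertex of valence one, delete the orbit of its edge and compose $f$ with the retraction.

(ii) If $M$ is reducible, there is a proper nonempty set of edge orbits whose union $Z$ is $f$-invariant. Collapse the components of $Z$. The new vertex stabilizers form a proper free factor system which $\Phi$ maps into itself, and hence onto itself. So each of its conjugacy classes is invariant. If the stabilizer of a component is nontrivial and was not a vertex stabilizer before, we first compute a tower for it. For this we apply the induction hypothesis to the component and a translate of $f$ which preserves it.

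(iii) Suppose that edges $e,e'$ meet in a vertex of valence two. They lie in distinct orbits since the rank is at least two. Let $Mw=\lambda w$ with $w>0$, and assume that $w_e\geq w_{e'}$. Collapse $e$ and stretch $e'$ over $e\cup e'$. This adds column $e$ to column $e'$ and deletes row and column $e$. The new matrix $M'$ satisfies $M'w'\leq\lambda w'$, where $w'$ is $w$ without the entry $w_e$.

Each move decreases the number of edge orbits. None increases $\lambda$ or the sum of the entries of $M$. We end with an irreducible matrix of size at most $3n$.

\emph{Step 2: Decreasing $\lambda$.} After $6n$ iterations every direction at a vertex is periodic.. Thus every illegal turn degenerates within $6n$ steps, by Lemma \ref{injective}, and we can test whether $f$ is a train track map. Suppose it is not. Then $\lambda>1$, and we use the eigenvector metric, in which the ratios of edge lengths are at most $\lambda^{3n}$.

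Subdivide at the preimages of vertices. This creates a vertex $P$ of valence two whose turn $\tau$ is illegal. Let $k\leq 6n+1$ be minimal such that $Df^k(\tau)$ is degenerate.

If $k=1$, the images of the two edges at $P$ begin with the same edge. Move $f(P)$ across that edge. This lowers an entry of an irreducible matrix and raises none, so $\lambda$ decreases.

If $k>1$, the turn $Df^{k-1}(\tau)$ is not based in the orbit of $P$. Subdivide at the $f^j$-preimages of vertices, where $j\geq1$ is minimal such that $\lambda^j$ exceeds all ratios of edge lengths. Every edge is properly subdivided. The two new edges which form $Df^{k-1}(\tau)$ have the same image. Let $h$ be the equivariant fold which identifies them, write $f=gh$, and replace $f$ by $hg$.

The subdivision and the fold preserve the stretch factor, the vertex groups and the irreducibility of the matrix. The vertex $P$ still has valence two, and $k$ has dropped. If the image of an edge now backtracks, tightening decreases $\lambda$. Otherwise we continue with the smaller $k$.

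There are at most $6n+1$ of these stages. Hence the number of edge orbits and the entries of $M$ remain polynomial. Once $\lambda$ has decreased we return to Step 1.

\emph{Step 3: Complexity.} An irreducible nonnegative integer matrix of size at most $3n$ and spectral radius at most $\lambda$ has entries at most $\lambda^{3n}$. Thus Step 2 is entered polynomially often, and the total number of moves is polynomial. The system of vertex groups can increase at most $2n$ times, which bounds the number of recursive calls.

Between two such times we keep the bases of the vertex groups and their automorphisms fixed. A move changes the quotient graph of groups by an equivalence which, like its inverse, is the identity on the nontrivial vertex groups. Each label of the new representative, or of these two equivalences, is a product of labels already at hand, their images under the vertex automorphisms, and inverses of these. The number of factors is polynomial in the number of edge orbits and the entries of $M$, independently of the lengths of the labels.

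So each move adds polynomially many instructions of the kind allowed in Lemma \ref{substitute}. The same holds for the path from a base vertex to its image, which we carry along. Composing the equivalences gives programs of polynomial size for the base change. Finally, the decisions we have to make are equality tests for labels and comparisons of spectral radii, since in (iii) we may try both choices.
\end{proof}

Given a tower, we replace $\Phi$ and all its train track maps by their $(6n)!$-th powers. In Sections \ref{sec:nielsen} to \ref{sec:periodic}, $(F,\Phi,T,f)$ denotes any member of the resulting tower. For every direction $d$ at a vertex, the orbit of $Df(d)$ is now fixed. There are two cases.

In the \emph{isometric case}, $f$ is an isometry which preserves each orbit of oriented edges.

In the \emph{expanding case}, $f$ stretches legal paths by a polynomial factor $\lambda\geq2$. We normalize the longest edge to have length one. The inverses of the edge lengths are then polynomial.

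\section{Nielsen paths and splitting time}\label{sec:nielsen}

In this section $f$ is expanding. It factors into folds of total length at most $B=3n\lambda$. The bounded cancellation lemma (see \cite[Lemma 3.1]{BFH97}) therefore shows that $f([x,y])$ lies in the $B$-neighborhood of $f_\#[x,y]$. For $f^k$ the corresponding constant is smaller than $B\lambda^k$.

Call a point $c\in[x,y]$ \emph{protected} if it is the midpoint of a legal subsegment of length $2B$. Then for every $k$,
\[f^k_\#[x,y]=f^k_\#[x,c]\cdot f^k_\#[c,y],\]
with a legal turn at $f^k(c)$.

We describe a point of an edge by its distance to an endpoint. This distance will always lie in the field $\mathbb Q(\lambda)$, of degree at most $3n$, and its bit size is the \emph{size} of the point. Exact arithmetic in this field takes polynomial time. By Liouville's inequality, a nonzero element of polynomial size has absolute value at least $2^{-K}$ with $K$ polynomial. Hence a nontrivial legal segment whose endpoints have polynomial size becomes longer than any given polynomial bound after polynomially many iterations. We use this repeatedly.

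A \emph{Nielsen arc} is a periodic geodesic with exactly one illegal turn, its \emph{tip}. It consists of two legal \emph{legs}. Its \emph{end directions} are the inward directions at its endpoints, and they are periodic.

A geodesic is \emph{split} if it is a concatenation, along legal turns, of Nielsen arcs and legal segments. Its \emph{pieces} are these Nielsen arcs and the maximal segments outside of them. The map $f_\#$ acts on a split geodesic piece by piece. Note also that $f_\#$ never increases the number of illegal turns of a geodesic.

A periodic direction $d$ is fixed by some $s$ of positive height. The $s$-iterates of a short segment in direction $d$ exhaust a legal ray $R_d$. If $d,d'$ are the end directions of a Nielsen arc, then $R_d$ and $R_{d'}$ begin with its legs and coincide from its tip on.

\begin{lemma}\label{arcs}
\begin{enumerate}
\item The map $f_\#$ permutes the Nielsen arcs of $T$.
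\item The two legs of a Nielsen arc have equal length, at most $B$. An illegal turn of a geodesic $\gamma$ is the tip of at most one Nielsen arc contained in $\gamma$.
\item If $[a,b]\neq[a,b']$ are Nielsen arcs with the same direction at $a$, then $[b,b']$ is a Nielsen arc with the given end directions at $b$ and $b'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $f_\#$ permutes the orbits of oriented Nielsen arcs, and these arcs have trivial stabilizers. This shows (1).

For (2), let $c_j\leq B$ be the length cancelled from each side of the turn in the $(j+1)$-st iteration. It is determined by $\gamma$. The lengths of the iterates of either leg are bounded and satisfy $\ell_{j+1}=\lambda\ell_j-c_j$. Therefore $\ell_0=\sum_{j\geq0}c_j\lambda^{-j-1}\leq B$.

For (3), some $s$ of positive height fixes both arcs, by Lemma \ref{injective}. So $[b,b']$ is periodic, and it is not legal. It is contained in the union of the two legal rays from $b$ and $b'$, which eventually coincide. Hence it has exactly one illegal turn, at the point where they meet.
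\end{proof}

\begin{lemma}\label{oneturn}
There are polynomially many orbits of Nielsen arcs. Their endpoints have polynomial size, and they can be listed in polynomial time. A geodesic with at most one illegal turn and endpoints of polynomial size is split after polynomially many iterations, whatever its length.
\end{lemma}
\begin{proof}
First let $V$ be an edge path with one illegal turn, and put $V_j=f^j_\#V$. Suppose that $V_j$ is not legal. From each of its two legs, take the shortest edge path of length at least $B$ which starts at the illegal turn, or the whole leg if it is shorter than $B$. The \emph{shape} of $V_j$ is the pair of projections of these paths to the graph $T/F$. It contains no labels.

If $V_{j+1}$ is not legal, then the two directions of its illegal turn lie in distinct orbits, by Lemma \ref{injective}. So the segment cancelled in passing from $V_j$ to $V_{j+1}$ is precisely the longest common initial segment of the projected images of the legs. It has length $c_j\leq B$, and $\lambda B-B\geq B$. Therefore the shape of $V_j$ determines $c_j$ and the shape of $V_{j+1}$.

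Let $k_1$ be minimal such that the $f^{k_1}$-image of every edge is longer than $B+1$. These images have polynomially many edges. For $j\geq k_1$, each half of the shape of $V_j$ occurs in the projection of $f^{k_1}(e)f^{k_1}(e')$ for some edges $e,e'$. This leaves polynomially many shapes. Thus, as long as $V_j$ is not legal, its shape follows a sequence which is periodic from a polynomial time $j_0$ on, with polynomial period $r$.

Extend $(c_j)_{j\geq j_0}$ periodically and put $\ell_j=\sum_{i\geq0}c_{j+i}\lambda^{-i-1}\leq B$. These numbers have polynomial size. Assume that $V_{j_0+r}$ is not legal. A leg of $V_{j_0}$ of length $\ell_{j_0}-\delta$ with $\delta>0$ would be recorded entirely in the shape, and it would have length $\ell_{j_0}-\lambda^r\delta$ at time $j_0+r$. This is impossible. So $V_j$ contains a subpath $\rho_j$ with two legs of length $\ell_j$, and $f_\#\rho_j=\rho_{j+1}$.

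Consider the outermost part of each leg of $\rho_{j_0}$, from its endpoint to the next vertex. After a polynomial number $k_2$ of iterations these parts are longer than $B$. The legs of $\rho_{j_0+k_2}$ are then initial segments of their images. Hence each of these legs is determined, \emph{with its labels} and up to translation, by the shape of $V_{j_0}$. The way in which the legs are joined is determined as well, since a direction forms an illegal turn with at most one direction from each orbit.

The same reasoning applies at time $j_0+r$. Consequently, if $V_{j_0+r+k_2}$ is not legal, then $\rho_{j_0+r+k_2}$ is a translate of $\rho_{j_0+k_2}$. It is a Nielsen arc, and $V_{j_0+r+k_2}$ is split.

Apply this to the smallest edge path containing a given Nielsen arc. By Lemma \ref{arcs}, every orbit of Nielsen arcs arises from a periodic shape. To list them, compute for each periodic shape the two legs as above. Apply $f$, translate one image so that the two images overlap at the tip, and tighten. Then test whether the result has one illegal turn and returns to its orbit under $f_\#^r$.

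Finally let $\gamma$ be as in the last statement, and let $V$ be the smallest edge path containing it. After polynomially many iterations, either the iterate of $\gamma$ is legal, or its illegal turn is the tip of a Nielsen arc $\rho$ in the iterate of $V$. If it contains $\rho$, then it is split. Otherwise one of its legs is shorter than that of $\rho$, by a nonzero amount of polynomial size. The deficit is multiplied by $\lambda$ in each step. After polynomially many further steps this leg has disappeared, and the path is legal.
\end{proof}

The limit $d_\infty(x,y)=\lim_k\lambda^{-k}d(f^kx,f^ky)$ is a pseudo-metric on $T$. Its metric quotient $\pi:T\to T_\infty$ is an $\mathbb R$-tree, on which elements of height one multiply distances by $\lambda$. The set $\pi([x,y])$ lies in the $B$-neighborhood of $[\pi x,\pi y]$. If $[x,y]$ is split, then $d_\infty(x,y)$ is the total length of its legal pieces.

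A \emph{chain} is a split geodesic without legal pieces. Call two end directions equivalent if they are equal or belong to one Nielsen arc. By Lemmas \ref{arcs} and \ref{oneturn}, this is an equivalence relation with finite classes. Let $\mathcal C$ be the bipartite graph whose vertices are these classes and the endpoints of Nielsen arcs. Each end direction defines an edge from its class to its base point.

Distinct periodic directions at a point form a legal turn. Hence reduced paths in $\mathcal C$ between endpoints correspond to chains, and $\mathcal C$ is a forest. By Lemmas \ref{injective} and \ref{arcs}, $f$ induces an automorphism of $\mathcal C$.

\begin{lemma}\label{junction}
Let $[x,a]$ and $[a,z]$ be split, with endpoints of polynomial size. Suppose that the last piece of $[x,a]$ is a Nielsen arc $[b,a]$, and that the first piece of $[a,z]$ is not $[a,b]$. Then $[x,z]$ is split after polynomially many iterations. Its pieces are the iterates of the given ones, except that the two pieces at $a$ may be replaced by a single Nielsen arc or legal segment. If one of the two is legal, so is the replacement.
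\end{lemma}
\begin{proof}
After one iteration both directions at $a$ are periodic. If they differ, the turn is legal. So suppose that both equal $d$, and let $u$ be the first piece of $[a,z]$.

If $u$ is a Nielsen arc, apply Lemma \ref{arcs}(3). If $u$ is legal, then after polynomially many iterations it begins with a segment of $R_d$ longer than $B$. The geodesic from $b$ to the end of $u$ then follows the legal ray from $b$ beyond the tip and continues along $u$. It is legal. In both cases the two outer directions are unchanged.
\end{proof}

We can now prove the main estimate.

\begin{proposition}\label{time}
A geodesic with $m$ illegal turns is split after a number of iterations which is polynomial in $N$, in $\log(m+2)$ and in the size of its endpoints.
\end{proposition}
\begin{proof}
In the first two steps all endpoints have polynomial size, and ``soon'' means after polynomially many iterations. We keep the names of points when we pass to iterates.

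\emph{Step 1: If $[x,y]$ is split and $[y,z]$ is legal, then $[x,z]$ is soon split.}

Iterate until all legal pieces of $[x,y]$ are longer than $2B+1$. By Lemma \ref{oneturn}, we may assume that $[x,y]$ has a last Nielsen arc $[b,a]$. Cancellation with a legal path cannot pass its tip, so $[x,b]\subset[x,z]$. The geodesic $[a,z]$ has at most one illegal turn and is soon split. Unless it then begins with the piece $[a,b]$, we are done by Lemma \ref{junction}.

If it does, then $[b,z]$ is legal. Should $[x,b]$ be trivial, there is nothing to prove. Should it end with a Nielsen arc, Lemma \ref{junction} applies. Otherwise it ends with a legal piece, which contains a vertex $c$ that has been protected in $[x,z]$ all along. Now $[x,c]$ is split and $[c,z]$ has at most one illegal turn. We conclude with Lemma \ref{oneturn}.

By repetition, the same holds if $[y,z]$ has a bounded number of illegal turns.

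\emph{Step 2: If $[x,y]$ and $[y,z]$ are split, then $[x,z]$ is soon split.}

Again make all legal pieces longer than $2B+1$. Write
\[[x,z]=[x,a]\cdot[a,b]\cdot[b,z],\]
where the outer parts consist of whole pieces of $[x,y]$ and $[y,z]$, and $[a,b]$ has at most three illegal turns.

If $[x,a]$ has fewer than four pieces, apply Step 1. If one of its last four pieces is legal, choose a protected vertex $c$ in it and apply Step 1 to $[c,z]$. The same arguments apply to $[b,z]$. We are left with the case that at least four consecutive Nielsen arcs adjoin $[a,b]$ on either side. By Step 1, $[a,b]$ is soon split.

If its iterate is trivial or a chain, then $a,b$ already lie in one component of $\mathcal C$, since $f$ is an automorphism of $\mathcal C$. So $[a,b]$ itself is trivial or a chain. The turns of $[x,z]$ at $a$ and $b$ consist of distinct periodic directions, and $[x,z]$ is split.

Otherwise the iterate of $[a,b]$ has a legal piece and at most three Nielsen arcs. At each of its ends, at most three whole Nielsen arcs cancel against the adjoining ones. Once they are removed, Lemma \ref{junction} applies at both ends.

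\emph{Step 3.} An edge path with $m$ illegal turns is a concatenation of $m+1$ legal edge paths. Group these in pairs, apply Step 2 to all pairs at once, and repeat. All points at which we concatenate are vertices, and they remain so under iteration. Hence each round needs a number of iterations which is polynomial in $N$ alone. There are $\lceil\log_2(m+1)\rceil$ rounds. Partial edges at the two ends are added afterwards by Step 1.
\end{proof}

\section{Growth of conjugacy classes}\label{sec:growth}

From now on we include the isometric case by means of the following convention. Its Nielsen arcs are the edges, every geodesic between vertices is a chain, there are no legal pieces, and $\mathcal C$ is the barycentric subdivision of $T$.

The \emph{size} of a geodesic is the logarithm of the length of its word, without initial and final label, plus the sizes of its endpoints. Lengths of conjugacy classes refer to the adapted basis.

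\begin{lemma}\label{axis}
Let $g\in F$ be hyperbolic in $T$, of cyclic length at most $2^L$. Then the axis of $\Phi^k(g)$ is split for some polynomial $k$.
\end{lemma}
\begin{proof}
We may assume that $f$ is expanding. Let $x$ be a vertex on the axis. Choose a polynomial $m$ such that any $m$ edges have total length more than $4B$. Apply Proposition \ref{time} to $[x,g^{2m+2}x]$. Its split iterate contains $2m+2$ periods of the axis of $\Phi^k(g)$. Every Nielsen arc of this iterate which meets the two middle periods lies in the axis. By Lemma \ref{arcs}(2), their translates define a splitting of the axis.
\end{proof}

\begin{proposition}\label{growth}
Suppose that $\Phi$ is atoroidal, and let $q\geq0$.
\begin{enumerate}
\item If $\gamma$ is split and not periodic, and if $\gamma$ and $f^q_\#\gamma$ have size at most $L$, then $q$ is polynomial.
\item If $g\neq1$ and $\Phi^q(g)$ have cyclic length at most $2^L$, then $q$ is polynomial.
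\end{enumerate}
\end{proposition}
\begin{proof}
The automorphisms of the vertex groups are atoroidal. By induction, we may assume (2) for them.

(1) A legal piece grows by the factor $\lambda^q$, so we may assume that $\gamma$ is a chain. Its orbit is determined by the orbits of its Nielsen arcs and of the turns between them. Hence one of these turns is not periodic. Since both of its directions are periodic, it is based at a vertex with nontrivial stabilizer $A$, and the orbits of both directions are fixed.

Let $s$ be an element of height one which fixes this vertex, and let $\Psi$ be the automorphism of $A$ it induces. Write the turn as $\{d,x_0d'\}$, where $d,d'$ are the chosen representative directions. If $sd=ud$ and $sd'=u'd'$ with $u,u'\in A$, then the labels of the iterates of the turn satisfy
\[x_{j+1}=u^{-1}\Psi(x_j)u'.\]
The elements $g_j=x_{j+1}x_j^{-1}$ satisfy $g_{j+1}=u^{-1}\Psi(g_j)u$, and $g_0\neq1$. The logarithms of the lengths of $g_0$ and $g_q$ are polynomial. Now apply (2) to $\Psi$.

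(2) If $g$ is elliptic, use the induction hypothesis. Otherwise we may assume by Lemma \ref{axis} that its axis is split. Let $\gamma=[x,g^2x]$ lie on the axis, where $x$ is an endpoint of a piece, or a vertex if the axis contains no Nielsen arc. If $f^j_\#\gamma=h\gamma$, then $\Phi^j(g)$ and $hgh^{-1}$ both carry the first half of this path to its second half, so they are equal. Thus $\gamma$ is not periodic. The size of $f^q_\#\gamma$ is polynomial, as it consists of two periods of the axis of $\Phi^q(g)$. Apply (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{twisted}(1)]
By symmetry we may assume that $q\geq0$. A bounded power of $\Phi$ has a tower by Proposition \ref{tower}. Both a bounded power of $\Phi$ and the change to the adapted basis alter logarithms of lengths by a polynomial amount. Apply Proposition \ref{growth}(2).
\end{proof}

\section{Fixed points and invariant rays}\label{sec:lifts}

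We call an element of height one a \emph{lift}. Two lifts are \emph{conjugate} if they are conjugate by an element of $F$. Note that $w(vt)w^{-1}=ut$ if and only if $wv=u\Phi(w)$.

A point $y\in T$ is \emph{stable} for a lift $s$ if $\sigma=[y,sy]$ is nontrivial and split, and if $\sigma\cdot s_\#\sigma$ is a geodesic with a legal turn at $sy$. In this case
\[X=\sigma\cdot s_\#\sigma\cdot s^2_\#\sigma\cdots\]
is a split ray. We say that $y$ is of \emph{Nielsen type} if $\sigma$ contains a Nielsen arc, and of \emph{legal type} otherwise.

\begin{lemma}\label{normal}
Given a program for a lift $s$, one can find in polynomial time a point which is fixed or stable for $s$.
\end{lemma}
\begin{proof}
In the isometric case, take a vertex $p$ and the midpoint of $[p,sp]$. It is fixed or lies on the axis of $s$, and the vertices of the axis are stable.

Assume that $f$ is expanding. For a split geodesic $[x,z]$, we can compute $d_\infty(x,z)$ by counting the occurrences of the listed Nielsen arcs. By binary search we can also locate its $i$-th Nielsen arc, or a point at prescribed $d_\infty$-distance from $x$ which is not interior to a Nielsen arc.

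Call $y$ \emph{aligned} if $\pi(sy)$ is an interior point of $[\pi y,\pi(s^2y)]$. We first find a point $y$ which is aligned or satisfies $d_\infty(y,sy)=0$. By Proposition \ref{time}, a polynomial iterate $p$ of the base vertex has the property that $[p,sp]$ and $[p,s^2p]$ are split. Put $\ell=d_\infty(p,sp)$, and let $o$ be the length of the overlap of $[\pi p,\pi(sp)]$ and $[\pi(sp),\pi(s^2p)]$. Choose $y\in[p,sp]$, not interior to a Nielsen arc, with
\[d_\infty(p,y)=\xi=\min\{o/\lambda,\ \ell/(\lambda+1)\}.\]
Then $\pi(sy)$ lies on $[\pi p,\pi(sp)]$, at distance $\ell-\lambda\xi\geq\xi$ from $\pi p$. If equality holds, then $d_\infty(y,sy)=0$. If not, then $\pi(sy)$ is the center of the tripod spanned by $\pi p,\pi(sp),\pi(s^2p)$. The point $\pi y$ lies on its leg towards $\pi p$, and $\pi(s^2y)$ lies on its leg towards $\pi(s^2p)$. So $y$ is aligned.

Suppose that $d_\infty(y,sy)=0$. After polynomially many iterations, $y$ is fixed or $[y,sy]$ is a chain. In the second case $s$ acts as an automorphism on the component of $\mathcal C$ which contains $y$. It has an axis there if and only if $[y,s^2y]$ contains more Nielsen arcs than $[y,sy]$. In that event the midpoint of the path from $y$ to $sy$ in $\mathcal C$ lies on the axis, as do its two neighbors on this path. One of these three vertices is a point of $T$, and this point is stable.

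If there is no axis, the midpoint is fixed. We are done unless it is a class of end directions. The rays $R_d$, for $d$ in this class, all have the same image in $T_\infty$. This image is a ray on which $s$ acts as multiplication by $\lambda$. Hence the tip of a Nielsen arc belonging to the class is aligned.

It remains to treat an aligned point $y$. Iterate until $\sigma=[y,sy]$ is split and has a legal piece longer than $4B$. Let $c$ be the midpoint of this piece. A point in the overlap of $\sigma$ and $s_\#\sigma$ is mapped by $\pi$ within distance $B$ of both $[\pi y,\pi(sy)]$ and $[\pi(sy),\pi(s^2y)]$. By alignment, it has $d_\infty$-distance at most $B$ from $sy$.

It follows that $c$ and $sc$ are protected points of $[y,s^2y]$, in this order. So for each $k$ the geodesic $[s^kc,s^{k+1}c]$ begins and ends by running forward along iterates of the chosen piece. By Proposition \ref{time} it is split for a polynomial $k$, and then $s^kc$ is stable.
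\end{proof}

For the remainder of this section we assume that $\Phi$ is atoroidal. Each of the following procedures produces candidates for a conjugator, and we check these with Proposition \ref{tools}. Thus we only have to show that a conjugator is found whenever this is claimed.

\begin{lemma}\label{nielsentype}
If $s$ has a stable point of Nielsen type, then $s$ has no fixed point, and all its stable points are of Nielsen type. Given two lifts with such points, one can decide in polynomial time whether they are conjugate, and find a conjugator.
\end{lemma}
\begin{proof}
Let $y$ be of Nielsen type, with ray $X$, and let $y'$ be fixed or stable for $s$. The number of illegal turns of $[s^ky,s^ky']$ is bounded in $k$, and in the isometric case so is its length. This is only possible if $y'$ is stable and its ray $X'$ eventually coincides with $X$. In particular $y'$ is of Nielsen type.

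Let $\rho_0,\rho_1,\dots$ and $\rho'_0,\rho'_1,\dots$ be the Nielsen arcs of $X$ and $X'$. The lift $s$ shifts both sequences by the same number $\nu\geq1$. The sequences eventually agree up to a shift of the index, and $s_\#$ is injective on Nielsen arcs. So one is a tail of the other, say $\rho'_0=\rho_{q\nu+i}$ with $q\geq0$ and $0\leq i<\nu$.

Let $W'$ be the subpath of $X'$ from $\rho'_0$ to $\rho'_\nu$, both included. Let $W$ be the subpath of $X$ from $\rho_i$ to $\rho_{i+\nu}$. Then $W'=s^q_\#W$.

The path $W$ is not periodic. Indeed, suppose that $s^j_\#W=gW$ with $j>0$. Then $g\neq1$, and $r=g^{-1}s^j$ fixes both $\rho_i$ and $s_\#\rho_i$. Lemma \ref{injective} gives $rs=sr$. So $g$ commutes with $s$, which is impossible.

Now let $(s,y)$ and $(s',y')$ be given by programs, and suppose that $s$ and $s'$ are conjugate. The above applies after a translation, which does not affect sizes. Hence $W$ and $W'$ have polynomial size, and $q$ is polynomial by Proposition \ref{growth}. We search for the first occurrence of a translate $wW'$ in a polynomial number of periods of $X$, and we do the same with the two lifts exchanged.

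One of the searches succeeds, and any occurrence yields a conjugator. Namely, if $wW'\subset X$, then $w\rho_0'=\rho_j$ and $w\rho'_\nu=\rho_{j+\nu}$ for some $j$. Thus $ws'$ and $sw$ agree on the end directions of $\rho'_0$, and so they are equal.
\end{proof}

\begin{lemma}\label{legaltype}
Let $y,y'$ be stable of legal type for lifts $s,s'$, with rays $X,X'$.
\begin{enumerate}
\item If $s=ws'w^{-1}$ for some $w$ such that $X$ and $wX'$ have the same end, then $w$ can be found in polynomial time.
\item If $s$ has a fixed point, then one can be found in polynomial time.
\item If $s$ has no fixed point, then all its stable rays have the same end.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $z\in X$ we have
\[d(z,sz)=d(y,sy)+(\lambda-1)d(y,z),\]
and similarly on $X'$. Compute the points $z\in X$ and $z'\in X'$ with
\[d(z,sz)=d(z',s'z')=\max\{d(y,sy),d(y',s'y')\}.\]
They lie in the first polynomially many periods. For large $k$, the points $s^kz$ and $s^kwz'$ lie on the common part of $X$ and $wX'$ and have the same displacement. So they coincide.

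The geodesic $[z,wz']$ lies in the union of two legal rays with the same end, and hence has at most one illegal turn. By Lemma \ref{oneturn} it is split after a polynomial number $k$ of iterations. A nontrivial split geodesic never collapses, so $s^kz=ws'^kz'$ for this $k$. Therefore $w$ is the unique element which carries the forward direction of $X'$ at $s'^kz'$ to that of $X$ at $s^kz$.

(2) Let $a$ be fixed by $s$. For large $k$ the geodesic $[a,s^ky]$ is split, and $[a,s^{k+1}y]$ extends it by a legal segment. These two geodesics contain the same Nielsen arcs, and $s_\#$ preserves their order. So it fixes each of them. Moving $a$ to the end of the last one, we may assume that the ray from $a$ to the end of $X$ is legal. It then equals $R_d$ for a direction $d$ fixed by $s$.

There are polynomially many fixed orbits of directions, and they can be read off from the images of the edges. Each is represented by a direction $d$ which is fixed by a unique lift $s_d$. The first vertex of $R_d$ after its initial point is stable for $s_d$. Apply (1) to $s$ and each $s_d$.

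(3) If two stable rays have different ends, the same argument shows that the line joining these ends is split and that $s$ fixes its Nielsen arcs. If there are none, then $s$ acts on the line as an expanding similarity. Either way $s$ has a fixed point.
\end{proof}

\begin{proposition}\label{conjugacy}
If $\Phi$ is atoroidal, one can decide in polynomial time whether two lifts given by programs are conjugate, and compute a conjugator. The conjugator is unique.
\end{proposition}
\begin{proof}
Uniqueness follows from Lemma \ref{roots}. By induction, the proposition holds for the vertex groups. Lemmas \ref{normal}, \ref{nielsentype} and \ref{legaltype} reduce us to the case that we know a fixed point of each of the two lifts.

Consider pairs $(a,s)$ consisting of a lift $s$ and a fixed point $a$ of $s$. The group $F$ acts on such pairs, and we can decide whether two of them lie in the same orbit. To this end, first translate one point to the other, if possible. If its stabilizer is trivial, the two lifts now agree. Otherwise we have to solve the conjugacy problem for two lifts of the automorphism of a vertex group.

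For each orbit of oriented Nielsen arcs which is fixed by $f_\#$, choose a representative $[a,b]$ and the lift $s$ which fixes it. Join the orbits of $(a,s)$ and $(b,s)$ by an edge. Together with the orbits of the two given pairs, this yields a graph of polynomial size.

The geodesic between two fixed points of a lift is invariant. By Proposition \ref{time} it is split, and so it is a chain of fixed Nielsen arcs. Hence the given lifts are conjugate if and only if their pairs lie in the same component of the graph. We obtain a conjugator by multiplying the translating elements along a path.

We have made polynomially many calls for the vertex groups, with inputs of polynomial size. Since the depth of the tower is at most $n$, the total time is polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{twisted}(2)]
Let $\Phi^m$ be the bounded power to which Proposition \ref{conjugacy} applies. By Lemma \ref{roots}, an element $w$ conjugates $vt$ to $ut$ if and only if it conjugates $(vt)^m$ to $(ut)^m$.
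\end{proof}

\section{Periodic conjugacy classes}\label{sec:periodic}

We now drop the assumption that $\Phi$ is atoroidal. Call two directions at the same point \emph{linked} if some element of positive height fixes both. Let $\mathcal K$ be the graph whose vertices are the end directions of Nielsen arcs. Two of them are joined by an edge if they are linked or if they are the two ends of a Nielsen arc. The group $F$ acts on $\mathcal K$, freely on its vertices.

\begin{proposition}\label{criterion}
Suppose that the automorphisms of all vertex groups are atoroidal. Then $\Phi$ is atoroidal if and only if every component of $\mathcal K$ has trivial stabilizer. This can be decided in polynomial time. If it fails, one can compute a nontrivial element with periodic conjugacy class.
\end{proposition}
\begin{proof}
Let $g\neq1$ stabilize the component of a direction $d$. Two adjacent vertices of $\mathcal K$ are fixed by a common element of positive height. Passing to powers of equal height and using Lemma \ref{injective}, we find a single such element $s$ which fixes all vertices on a path from $d$ to $gd$. Both $s$ and $gsg^{-1}$ fix $gd$, so they are equal. Thus the class of $g$ is periodic.

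Conversely, let $g\neq1$ commute with an element $s$ of positive height. If $g$ fixed a vertex of $T$, this vertex would be unique and hence fixed by $s$. Then $g$ would have a periodic class in a vertex group. So $g$ is hyperbolic.

By Lemma \ref{axis} and periodicity, the axis of $g$ is split. It has no legal piece, since the translation lengths of the iterates of $g$ are bounded. The elements $s$ and $g$ shift its sequence of Nielsen arcs by integers $i$ and $j$, where we may assume that $j>0$. Then $g^{-i}s^j$ fixes all these arcs. So the two directions at each junction are linked, and the axis defines a $g$-invariant line in $\mathcal K$.

It remains to compute $\mathcal K/F$. Its vertices, and the edges which come from Nielsen arcs, are provided by Lemma \ref{oneturn}, or by $T/F$ in the isometric case. At a point with trivial stabilizer there are only finitely many directions, and any two periodic ones are linked.

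Let $d,d'$ be periodic directions at a vertex with nontrivial stabilizer $A$. Their orbits are fixed, so they are fixed by unique lifts $s_d,s_{d'}$. For $a\in A$, the directions $d$ and $ad'$ are linked if and only if $s_d^j=as_{d'}^ja^{-1}$ for some $j\geq1$. By Lemma \ref{roots}, applied to the automorphism of $A$, this is equivalent to $s_d=as_{d'}a^{-1}$. Proposition \ref{conjugacy} for $A$ shows that there is at most one such $a$, and it finds this element in polynomial time.

We thus obtain $\mathcal K/F$ as a graph of polynomial size. Once a representative is chosen for each vertex, each edge carries a translating element of $F$, given by a program. Choose a maximal forest. The stabilizers of the components of $\mathcal K$ are generated, up to conjugacy, by the products of these elements along the fundamental cycles. We test each product for triviality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
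Passing to a power of $\Phi$ does not change the set of periodic conjugacy classes, and $\Vert\Phi^m\Vert\leq\Vert\Phi\Vert^m$. Replace $\Phi$ by its power of exponent $\vert{\rm GL}(n,\mathbb Z/3)\vert$ and apply Proposition \ref{tower}. If it returns an invariant factor of rank one, then its generator has a periodic class.

Otherwise we have a tower. Apply Proposition \ref{criterion} to its members, treating each one after its vertex groups. If a periodic class appears, express it in the original basis and stop. If none appears, then all members are atoroidal, including $\Phi$ itself. By \cite{BF92,Br00}, this second outcome occurs precisely if the mapping torus of $\Phi$ is hyperbolic.
\end{proof}

\end{document}
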